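\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,enumerate}
\usepackage[height=22.5cm,width=15cm]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\dv}{div}
\newcommand{\parag}[1]{\paragraph{\sc #1.}}
\newcommand{\fin}{\hfill$\blacksquare$}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}
\title{The Torelli problem for vanishing periods.}
\author{Claude}
\date{Autonomous unpublished manuscript}
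\maketitle

\section*{Abstract.}

Hertling conjectured that an isolated hypersurface singularity is determined, up to right equivalence, by its Brieskorn lattice together with its Milnor lattice and Seifert form. We prove, for all isolated singularities, that these data leave only finitely many possibilities. We then prove a generic Torelli theorem which assumes neither quasi-homogeneity nor non-degeneracy. It applies as soon as the number of variables is large compared with the ratio of the {\L}ojasiewicz exponent to the multiplicity. For Newton non-degenerate germs we obtain generic Torelli in any number $n\geq 3$ of variables, for every convenient polyhedron far enough from the origin. The main new tool is a bound for products of the ideals of the microlocal $V$-filtration.

\parag{Key words} Vanishing period, Brieskorn module, (a,b)-module, Torelli theorem, $\mu$-constant family.

\parag{AMS Classification} 32S25, 32S35, 32S40, 14C34.

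\tableofcontents

\section*{Introduction.}

In [B.~09] D.~Barlet attaches to a single vanishing period an (a,b)-module, its theme, and studies how it varies with parameters, as it does in a $\mu$-constant family. The present article deals with the inverse problem: how much of a singularity can be recovered from its vanishing periods?

Let $f:(\C^n,0)\to(\C,0)$ have an isolated critical point. For a holomorphic $n$-form $\omega$ and a cycle $\gamma$ in the Milnor lattice $H(f)$, the period $s\mapsto\int_{\gamma_s}\omega/df$ has an expansion in
$$\Xi:=\sum_{\alpha\in\,]0,1]\cap\mathbb{Q},\ j\geq0}\C[[s]]\,s^{\alpha-1}(\log s)^j .$$
Under $a=\times s$ and $b=\int_0^s$ this expansion generates a theme. Letting $\omega$ and $\gamma$ vary embeds the Brieskorn module of $f$ in $\mathrm{Hom}(H(f),\Xi)$. We say that $f$ is {\bf determined by its periods} if every isometry of Seifert forms $H(f)\to H(f')$ which matches the Brieskorn modules comes, up to sign, from a change of coordinates carrying $f$ to $f'$.

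C.~Hertling conjectured that these data determine the right equivalence class (see [H.~95]), and later that the statement about isometries holds inside each $\mu$-homotopy class [H.~11]. The period map is an immersion ([S.~91], [H.~02a]). The conjectures are proved in modality at most two [G-H] and for Brieskorn--Pham singularities with pairwise coprime exponents [H.~11]. The closest predecessor of our work is [H.~02b], which proves generic injectivity for semi-quasi-homogeneous singularities whose weights satisfy $n/2-\sum w_i\geq4$. This forces $n\geq9$.

\bigskip

We obtain the following results.
\begin{enumerate}
\item Theorem \ref{finite}: {\bf every} isolated singularity is determined by its periods up to finitely many right equivalence classes. Their number is bounded in terms of $n$ and $\mu$.
\item Theorem \ref{many}: let $f$ be {\bf any} isolated singularity of multiplicity $m\geq3$, and let $k$ be an integer with $|z|^{k-1}=o(|\nabla f|)$. If
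$$n\geq400\,\Big(\frac{k}{m-1}\Big)^4,$$
then $f+h$ is determined by its periods for general $h$ of order at least $k$. This covers all superisolated singularities of multiplicity $\geq 3$ in sufficiently many variables. It also covers every singularity of multiplicity $\geq3$, once enough cubes of new variables are added. It follows from an intrinsic criterion, Theorem \ref{criterion}.
\item Theorem \ref{newton}: generic Torelli for Newton non-degenerate and for semi-quasi-homogeneous germs, from $n=3$ on. It applies to $d\Gamma$ for every convenient Newton polyhedron $\Gamma$ and every $d\geq24$, and to all weights with $n/2-\sum w_i\geq5/2$. The principal part may be {\bf arbitrary}; only the higher terms have to be general.
\end{enumerate}
In all three results the second germ $f'$ is arbitrary. It is not assumed to be a deformation of $f$. We do not prove the full conjecture: for special germs, and outside the stated ranges, we only obtain finiteness.

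Recovering part of a Jacobian algebra from the derivative of a period map is the method of [Do.~83], and the passage from variational to generic Torelli follows [C-D-T]. Going from the algebra to the function is in the spirit of [M-Y]. In our situation there is no grading, and only a quotient of the algebra is visible. Two arguments overcome this. Proposition \ref{product} replaces the counting of degrees. Lemma \ref{diff} uses the variation a second time, to show that the coordinates one finds are already almost the right ones.

\section{The Brieskorn module and its ideals.}

\subsection{Reminders.}

Let $n\geq2$, and let $\m$ be the maximal ideal of $\Oc:=\C\{z_1,\dots,z_n\}$. A {\bf singularity} is a germ $f\in\m^2$ with an isolated critical point. We put $f_i:=\partial_if$, $J:=(f_1,\dots,f_n)$, $A:=\Oc/J$ and $\mu:=\dim A$. For an ideal $\mathfrak a$, we write $\partial\mathfrak a$ for the ideal generated by $\mathfrak a$ and the first derivatives of its elements. Objects attached to a second germ $f'$ carry a prime.

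The Brieskorn module of $f$ is
$$E:=\Oc[[b]]\Big/\sum_iD_i\,\Oc[[b]],\qquad D_i:=f_i-b\partial_i,\qquad a:=f+b^2\partial_b .$$
It is the $b$-adic completion of the lattice $\Omega^n/df\wedge d\Omega^{n-2}$ of [Br.~70], the class $[\phi]$ corresponding to $\phi\,dz$. So the classes of elements of $\Oc$ are dense, $E/bE=A$, and
\begin{equation}\label{rule}
[f_i\phi]=b\,[\partial_i\phi].
\end{equation}
Integration identifies $G:=E[b^{-1}]$ with the space of monodromy equivariant maps $H(f)\to\Xi[b^{-1}]$. Let $G^\alpha$ be the generalized eigenspace of $b^{-1}a$ for the eigenvalue $\alpha$, and put $V^\alpha:=\prod_{\kappa\geq\alpha}G^\kappa$. This filtration induces filtrations $V^\alpha E$ and $V^\alpha A$. The jumps $\alpha_1\leq\dots\leq\alpha_\mu$ of the latter form the spectrum. They lie in $]0,n[$ and are symmetric about $n/2$. In particular $V^n\subset E\subset V^{>0}$.

The Seifert form determines the monodromy. Hence an isometry of Seifert forms $\rho:H(f)\to H(f')$ induces an isomorphism $\rho_*:G\to G'$ compatible with $a$, $b$ and $V$.

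\begin{defn}
We call $\rho$ a {\bf period isomorphism} if $\rho_*E=E'$. The singularity $f$ is {\bf determined by its periods} if, for every singularity $f'\in\Oc$ and every period isomorphism $\rho:H(f)\to H(f')$, there is a coordinate change $\psi$ with $f=f'\circ\psi$ which induces $\rho$ or $-\rho$.
\end{defn}

We shall use the following known facts.

\begin{enumerate}
\item[(F1)] ([S-S], [H.~02a, Ch.~10].) The subspaces $\gr_V^\alpha E\subset G^\alpha$ are the steps $F^{\lfloor n-\alpha\rfloor}$ of Steenbrink's Hodge filtration on the generalized eigenspaces of the monodromy. This mixed Hodge structure is polarized by a form which depends only on the Seifert form. For this form $\gr_V^\alpha E$ and $\gr_V^{n-1-\alpha}E$ are orthogonal complements, and $\gr_V^\alpha A$ is dual to $\gr_V^{n-\alpha}A$.

\item[(F2)] ([V.~82], [S.~91].) Let $F_t$ be a holomorphic $\mu$-constant family over a manifold $S$. The $H(F_t)$ form a local system, so the $G_t^\alpha$ form flat bundles. The spectrum is constant, so the $V^\alpha A_t$, and the $V^\alpha E_t$ modulo $V^M$ for large $M$, form holomorphic bundles. For a tangent vector $v$,
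\begin{equation}\label{GM}
\nabla_v[\phi]=[\partial_v\phi]-b^{-1}[\phi\,\partial_vF].
\end{equation}
The map $v\mapsto\partial_vF\in A_t$ is the {\bf Kodaira--Spencer map}.

\item[(F3)] ([J-K-S-Y, Prop.~1.4 and its proof].) The microlocal $V$-filtration of $\Oc[b,b^{-1}]$ consists of $\Oc$-submodules and induces $V$ on $G$. Let $\widetilde V^\alpha\subset\Oc$ be the ideal of constant terms of the elements of its $\alpha$-th step which lie in $\Oc[b]$. Then $\widetilde V^\alpha$ maps onto $V^\alpha A$.

\item[(F4)] ([V-K], [S.~88]; see also [J-K-S-Y, 1.5--1.7].) Let $f$ be convenient and Newton non-degenerate, and let $W$ be the set of linear forms equal to $1$ on a compact facet of its polyhedron. Or let $f$ be semi-quasi-homogeneous of degree $1$ for the weights $w$, and let $W:=\{w\}$. Let $\Nc^\alpha$ be the ideal generated by the monomials $z^\nu$ with $w(\nu+(1,\dots,1))\geq\alpha$ for all $w\in W$. Then $V^\alpha E$ is the closure of $[\Nc^\alpha]$.
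\end{enumerate}

Suppose that $f+th$ is $\mu$-constant for $t\in\C$, and put $f':=f+h$. Let $\Pi:H(f')\to H(f)$ be the parallel transport. Taylor's formula, applied in each $G^\alpha$, and (\ref{GM}) give
\begin{equation}\label{taylor}
\Pi_*[\phi]'=\sum_{p\geq0}\frac{(-1)^p}{p!}\,b^{-p}[h^p\phi]\qquad(\phi\in\Oc).
\end{equation}

In a $\mu$-constant family, $\Oc_{\C^n\times S}/(\partial_zF)$ is locally free over $\Oc_S$ with fibres $A_t$. So a holomorphic function lying in $J_t$ for all $t$ is locally of the form $\xi F$, where $\xi=\sum\xi_i(z,t)\partial_i$ is holomorphic. This gives the standard infinitesimal Torelli argument.

\begin{lemma}\label{trivial}
If $E_t$ is flat along a $\mu$-constant family, the Kodaira--Spencer map vanishes identically. If it vanishes identically, parallel transport is induced by right equivalences.
\end{lemma}

\parag{Proof} For the first assertion take $\phi=1$ in (\ref{GM}). For the second, restrict to a disc and write $\partial_tF=\xi F$. The flow of $\partial_t-\xi$ preserves $F$, hence also its relative critical locus $z=0$. \fin

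\subsection{The ideals $I^\alpha$.}

We use a variant of $\widetilde V^\alpha$ defined directly by periods, because it is easy to follow in families.

\begin{defn}
Let $U^\alpha$ be the set of $\phi\in\Oc[[b]]$ such that $[\psi\phi]\in V^\alpha$ for all $\psi\in\Oc$. Let $I^\alpha\subset\Oc$ be the ideal of constant terms of the elements of $U^\alpha$.
\end{defn}

\begin{lemma}\label{ideals}
\begin{enumerate}[i)]
\item $I^\alpha$ contains $\widetilde V^\alpha$, and its image in $A$ is $V^\alpha A$.
\item $\partial I^\alpha\subset I^{\alpha-1}$ and $JI^{\alpha-1}\subset I^\alpha$.
\item In a $\mu$-constant family, if $\phi_t\in U_t^\alpha$ is holomorphic in $t$, then $\partial_v\phi\in U_t^{\alpha-1}$.
\item If $\tau$ is in the image of the Kodaira--Spencer map, then $\tau V^\alpha A\subset V^{\alpha+1}A$.
\end{enumerate}
\end{lemma}

\parag{Proof} Assertion i) follows from (F3). By (\ref{rule}),
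$$b[\psi\,\partial_i\phi]=[\psi f_i\phi]-b[\phi\,\partial_i\psi]\qquad\text{and}\qquad[\psi D_i\phi]=b[\phi\,\partial_i\psi].$$
So $\partial_iU^\alpha\subset U^{\alpha-1}$ and $D_iU^{\alpha-1}\subset U^\alpha$, which gives ii). As $\nabla$ preserves $V$, formula (\ref{GM}) applied to $\psi\phi$ gives iii). For iv), let $e$ be a section of $V^\alpha E$. Then $b\nabla_ve$ lies in $V^{\alpha+1}E$, and its class in $A$ is $-\partial_vF\cdot e$. \fin

\subsection{Products and orders of vanishing.}

Our generic Torelli criterion rests on the next statement.

\begin{prop}\label{product}
Let $p\geq1$ be an integer. If $\alpha+\alpha'>n+p-1$, then
$$I^\alpha\cdot I^{\alpha'}\subset J^p .$$
\end{prop}

\parag{Proof} We use K.~Saito's construction of the higher residue pairing [KS.~83]. The $D_i$ commute, and they are invertible on $\Oc[(f_1\cdots f_n)^{-1}][[b]]$. Put $\mathbf D:=D_1\cdots D_n$ and $\phi^*(b):=\phi(-b)$. Let $\Res$ be the Grothendieck residue along $|f_1|=\dots=|f_n|=\varepsilon$, and set
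$$\langle\phi,\phi'\rangle:=\Res\big(\phi'^*\cdot\mathbf D^{-1}\phi\big)\in\C[[b]].$$
This vanishes if $\phi\in D_i\Oc[[b]]$, because there is then no pole along $f_i=0$. By integration by parts it also vanishes if $\phi'\in D_i\Oc[[b]]$. So it defines a sesquilinear pairing on $E$, and on $G$.

From $[a,D_i]=bD_i$ we get $\mathbf D^{-1}a=(a+nb)\mathbf D^{-1}$, whence
$$\langle b^{-1}ae,e'\rangle+\langle e,b^{-1}ae'\rangle=(b\partial_b+n)\langle e,e'\rangle .$$
Therefore $\langle G^\kappa,G^{\kappa'}\rangle\subset\C\,b^{\kappa+\kappa'-n}$, this being zero when the exponent is not an integer. Under our hypothesis $\langle V^\alpha,V^{\alpha'}\rangle\subset b^p\,\C[[b]]$.

Let $\phi\in U^\alpha$ and $\phi'\in U^{\alpha'}$ have constant terms $\phi_0$ and $\phi'_0$. Since $[z_i,D_j]=\delta_{ij}b$, we have
$$(\mathrm{ad}\,z)^\nu(\mathbf D^{-1})=(-b)^{|\nu|}\,\nu!\,\prod_iD_i^{-\nu_i-1}.$$
So, for $\psi\in\Oc$, the series $b^{|\nu|}\Res\big(\psi\phi'^*\prod D_i^{-\nu_i-1}\phi\big)$ is a linear combination of the pairings $\langle z^{\nu'}\phi,z^{\nu-\nu'}\psi\phi'\rangle$. These are divisible by $b^p$. Taking the coefficient of $b^{|\nu|}$ gives
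$$\Res\frac{\psi\,\phi_0\,\phi_0'}{f_1^{\nu_1+1}\cdots f_n^{\nu_n+1}}=0\qquad\text{for all }\psi\in\Oc\text{ and }|\nu|<p .$$
By local duality $\phi_0\phi_0'$ lies in every ideal $(f_1^{\nu_1+1},\dots,f_n^{\nu_n+1})$ with $|\nu|<p$. The intersection of these ideals is $J^p$, because $\Oc$ is free over $\C\{f_1,\dots,f_n\}$. \fin

\bigskip

The algebra $A$ is Gorenstein and the spectrum is symmetric. So the case $p=1$ and a count of dimensions give back the classical duality
\begin{equation}\label{ann}
\Ann(V^{>\alpha}A)=V^{n-\alpha}A,\qquad\Ann(V^{\alpha}A)=V^{>n-\alpha}A .
\end{equation}

\begin{lemma}\label{order}
\begin{enumerate}[i)]
\item For every integer $q\geq1$ we have $V^{>\alpha_1+q-1}A\subset\m^qA$.
\item If $f\in\m^m$ and $\alpha>n/m$, then $V^\alpha A\subset\m^qA$ for $q=\lceil(m-1)(\alpha-n/m)\rceil$. In particular $\alpha_1\leq n/m$.
\end{enumerate}
\end{lemma}

\parag{Proof} As $V^{>\alpha_1}A\neq A$, we have $I^{>\alpha_1}\subset\m$. By Lemma \ref{ideals}, all derivatives of order $<q$ of an element of $I^{>\alpha_1+q-1}$ then vanish at $0$. This proves i).

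For ii) we show that $\widetilde V^\alpha\subset\m^q$. We may assume that $f$ is a polynomial. By the semicontinuity theorem [S-Y, Th.~4.1], the condition $\widetilde V^\alpha\not\subset\m^q$ is open in the family $f+t\sum z_i^m$. So we may assume that the part of degree $m$ of $f$ has an isolated singularity. Let $J_0$ be its Jacobian ideal.

Let $\phi\in I^\alpha$ have order $d$, and put $p:=\lfloor d/(m-1)\rfloor+1$. For degree reasons the initial form of $\phi$ is not in $J_0^p$, which is the initial ideal of $J^p$. Let $e\geq0$ be the least integer with $\alpha+(e+n)/m>n+p-1$. By (F4) we have $\m^e\subset I^{(e+n)/m}$, so Proposition \ref{product} gives $\phi\,\m^e\subset J^p$. In particular $e\geq1$. The socle of $\C[z]/J_0^p$ lies in degree $n(m-2)+(p-1)(m-1)$. Hence
$$n(m-2)+(p-1)(m-1)\leq d+e-1\leq d+m(n+p-1-\alpha)-n .$$
This says that $m\alpha-n\leq d+p-1\leq dm/(m-1)$, so $d\geq q$. \fin

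\section{Finiteness.}

\subsection{The variety of period isomorphisms.}

An {\bf algebraic family} is a polynomial $F\in\Oc(S)[z]$, with $S$ smooth, irreducible and quasi-projective, whose germs at $z=0$ form a $\mu$-constant family. A flat bundle on $S$ has a unique algebraic structure with regular singularities, and flat morphisms are algebraic for these structures [De.~70]. We always use them.

\begin{lemma}\label{regular}
After $S$ is replaced by a dense Zariski open subset, the following hold.
\begin{enumerate}[i)]
\item The mixed Hodge structures of (F1) form an admissible variation.
\item For all $\nu$ and $M$, the section $[z^\nu]$ of the flat bundle $V^{>0}/V^M$ is algebraic.
\end{enumerate}
\end{lemma}

\parag{Proof} Consider the mixed Hodge module of vanishing cycles of $F$ on $\C^n\times S$. Its summand supported on $\{0\}\times S$ is generically an admissible variation [S.~90]. Its general fibres are the structures of (F1), since the restriction to a general $t$ is non-characteristic. This gives i).

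The cohomology of the affine varieties $\{F_t=s\}$ forms a regular singular Gauss--Manin bundle over a dense open subset of $S\times\C$. After shrinking $S$, the complement of this open set coincides with $S\times\{0\}$ near $s=0$. The form $z^\nu dz/dF$ is an algebraic section of one of Deligne's lattices along $s=0$. The quotient of this lattice by a high power of $s$ is a regular singular flat bundle on $S$. Evaluation on the vanishing cycles defines a flat, hence algebraic, map from this quotient to $V^{>0}/V^M$. It sends our section to $[z^\nu]$. \fin

\bigskip

We call a family {\bf regular} if it has these two properties. The $E_t/V^n$ then form an algebraic subbundle of $V^{>0}/V^n$.

\begin{prop}\label{R}
Let $F$ and $F'$ be regular families over $S$ and $S'$. The triples $(t,t',\rho)$, where $\rho:H(F_t)\to H(F'_{t'})$ is a period isomorphism, form an algebraic variety $R$, finite over $S\times S'$, on which $\rho$ is locally constant.
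\end{prop}

\parag{Proof} By (F1), $\rho$ is an integral Hodge class of the admissible variation $\mathrm{Hom}(H(F_t),H(F'_{t'}))$. It is an isometry on each graded piece for the weight. So the square of its image in $\gr^W_0$ is a constant.

The integral Hodge classes of $\gr_0^W$ with a given square form an algebraic variety, finite over $S\times S'$ [C-D-K]. Such a class has at most one lift to an integral Hodge class of the mixed variation. The locus where a lift exists is the zero locus of an admissible generalized normal function, and so it is algebraic [B-P-S, \S3].

On this locus, being an isometry of Seifert forms is a locally constant condition. Where it holds, $\rho_*$ is a flat isomorphism between the two bundles $V^{>0}/V^n$. It is therefore algebraic on a resolution of the locus. So the condition $\rho_*E_t=E'_{t'}$ is Zariski closed. \fin

\subsection{The finiteness theorem.}

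A singularity with Milnor number $\mu$ is right equivalent to its $(\mu+1)$-jet. By Lemma \ref{regular} and Noetherian induction, the variety of these jets is a finite union of regular families.

\begin{thm}\label{finite}
For all $n$ and $\mu$ there is an integer $N(n,\mu)$ with the following property. If $f$ is any singularity in $n$ variables with Milnor number $\mu$, the singularities $f'$ admitting a period isomorphism $H(f)\to H(f')$ fall into at most $N(n,\mu)$ right equivalence classes.
\end{thm}

\parag{Proof} It is enough to treat one pair of regular families. Stratify the map $R\to S$ of Proposition \ref{R} into smooth morphisms. Each fibre is then a union of connected manifolds, and their number is bounded independently of $t\in S$. Along one of these manifolds, $E'_{t'}=\rho_*E_t$ with $t$ fixed and $\rho$ flat. By Lemma \ref{trivial}, all the corresponding $F'_{t'}$ are right equivalent. \fin

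\bigskip

The same variety reduces generic Torelli to a problem about families.

\begin{cor}\label{extend}
Let $F$ be an algebraic family over $S$. There is a dense Zariski open set $S^0$ with the following property. Let $t_0\in S^0$, and let $\rho:H(F_{t_0})\to H(f')$ be a period isomorphism. After a coordinate change in $f'$, there is a holomorphic $\mu$-constant family $F'_t$, defined near $t_0$, such that $F'_{t_0}=f'$ and the flat extension of $\rho$ is a period isomorphism for all $t$.
\end{cor}

\parag{Proof} We may assume $F$ regular. Let $F'$ run through finitely many regular families covering the jets, and cut each $R$ into smooth irreducible pieces. Choose $S^0$ so that each piece is smooth or empty over it. A smooth morphism has a local holomorphic section through each point. \fin

\section{Families of period isomorphisms.}

\subsection{Recovering the coordinates.}

\begin{defn}
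A period isomorphism $\rho:H(f)\to H(f')$ is {\bf $\alpha$-normalized} if there are a unit $e\in\Oc$ and a coordinate change $\chi$ tangent to the identity such that
$$\rho_*[\phi]\equiv[e\cdot\phi\circ\chi]'\quad\text{modulo }bE'+V^\alpha,\qquad\text{for all }\phi\in\Oc .$$
\end{defn}

This property survives any coordinate change in $f'$ which is tangent to the identity.

\begin{prop}\label{coord}
Let $F_t$ and $F'_t$ be holomorphic $\mu$-constant families over a germ of manifold $(S,0)$, related by a flat family $\rho$ of period isomorphisms. Suppose that the Kodaira--Spencer image of $F$ contains $V^{>\beta}A_t$ for all $t$. Put $\alpha:=n-\beta$, let $\bb_t\subset\Oc$ be the inverse image of $V^\alpha A_t$, and suppose that $\bb_0\subset\m^2$.

Then, after a holomorphic family of coordinate changes in $F'$, the isomorphism $\rho$ is $\alpha$-normalized. Moreover $F'-F$ and all its first derivatives, in $z$ and in $t$, belong to $\bb_t$ for all $t$.
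\end{prop}

\parag{Proof} Let $\Phi:A_t\to A'_t$ be induced by $\rho_*$. It preserves $V$. As $\rho_*$ commutes with $a$ and $b\nabla_v$, the map $\Phi$ turns multiplication by $F$ and by $\partial_vF$ into multiplication by $F'$ and by $\partial_vF'$.

Choose a unit $x_0$ such that $\Phi(x_0)$ is a unit, and put $\varphi(x):=\Phi(x_0x)/\Phi(x_0)$. Then $\varphi$ preserves $V$, and
$$\varphi(1)=1,\qquad\varphi(F)=F',\qquad\varphi(\partial_vF)=\partial_vF' .$$
Moreover $\varphi(\tau x)=\varphi(\tau)\varphi(x)$ for $\tau\in V^{>\beta}A_t$. Since $V^{>\beta}A_t$ is an ideal,
$$\varphi(\tau)\varphi(xy)=\varphi(\tau xy)=\varphi(\tau x)\varphi(y)=\varphi(\tau)\varphi(x)\varphi(y).$$
By (\ref{ann}), $\varphi$ induces an isomorphism of algebras $A_t/V^\alpha\to A'_t/V^\alpha$.

At $t=0$ these algebras have embedding dimension $n$. So holomorphic lifts of the $\varphi(z_i)$ form a coordinate system, and we use it for $F'$. The two algebras are then the same quotient $\Oc/\bb_t$, and $\varphi$ induces the identity on it. Thus $\Phi$ induces multiplication by a unit, and $F'-F$ and $\partial_v(F'-F)$ lie in $\bb_t$. Finally $\partial_i(F'-F)\in J'_t+J_t\subset\bb_t$. \fin

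\begin{lemma}\label{diff}
In this situation write $F'-F=h+\xi F$, with $h$ and $\xi=\sum\xi_i\partial_i$ holomorphic in $(z,t)$. Let $\delta\geq0$. Suppose that, at $t=0$, all first derivatives of $h$ in $z$ and $t$ have their classes in $V^{\alpha-\delta}A$. Let $T\subset A$ be an ideal contained in the Kodaira--Spencer image at $t=0$. Then, at $t=0$,
$$\xi_i\in\Ann\big(T\cdot V^{>\beta+\delta}A\big).$$
\end{lemma}

\parag{Proof} Let $\bb^-$ and $\widetilde T$ be the inverse images in $\Oc$ of $V^{\alpha-\delta}A$ and $T$. Differentiate the identity $F'-F=h+\xi F$ with respect to a coordinate $y$ of $\C^n\times S$, and set $t=0$. We find $\xi(\partial_yF)\in\bb^-$.

The coordinates $z_i$ give $\xi(J)\subset\bb^-$. The coordinates of $S$ then give $\xi(\widetilde T)\subset\bb^-$. For $\tau\in\widetilde T$ we deduce
$$\xi_i\,\tau=\xi(z_i\tau)-z_i\,\xi(\tau)\in\bb^- ,$$
and we conclude by (\ref{ann}). \fin

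\subsection{A normal form.}

\begin{lemma}\label{normal}
Let $f\in\m^3$ be a singularity. Let $\pp,\kk\subset\m^2$ be ideals, with $\kk$ of finite codimension, and put $\cc:=J+\pp$. Suppose that
$$\pp^2\,\partial J+\cc\,\partial\kk\subset\m\,\cc\,J+\kk .$$
Then every $f'\in f+\cc J+\kk$ is carried into $f+\kk$ by a coordinate change tangent to the identity.
\end{lemma}

\parag{Proof} Put $\Mc_j:=\m^j\cc J+\kk$. We have $\partial\cc\subset\m$ and $\cc^2=\cc J+\pp^2$. So the hypothesis gives $\cc\,\partial\Mc_0\subset\Mc_1$.

Suppose that $f'=f+\xi f+h$, with $h\in\kk$ and all $\xi_i\in\m^j\cc$. Then $\xi(\Mc_0)\subset\Mc_{j+1}$. Modulo $\Mc_{j+1}$ we therefore have $\xi f'\equiv\xi f$, and $\xi^pf'\equiv0$ for $p\geq2$. The time one flow of $-\xi$ is tangent to the identity, and it carries $f'$ to $e^{-\xi}f'\in f+\Mc_{j+1}$. We conclude by induction, since $\Mc_j=\kk$ for large $j$. \fin

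\subsection{The sign.}

\begin{lemma}\label{sign}
Let $\gamma$ be an isometry of the Seifert form of $f$. Let $\theta>n/2$ be such that the spectrum meets $]n-\theta,\theta[$. Suppose that $\gamma_*$ preserves $\gr_V^\kappa E$ for all $\kappa<\theta$, and that it has a single eigenvalue on $\bigoplus_{\kappa<\theta}\gr_V^\kappa A$. Then $\gamma=\pm1$.
\end{lemma}

\parag{Proof} By the orthogonality in (F1), $\gamma_*$ preserves $\gr_V^\kappa E$ for every $\kappa$. So $\gamma$ is an automorphism of an integral polarized mixed Hodge structure, and it has finite order. Let $c$ be the given eigenvalue. By duality, $c^{-1}$ is the only eigenvalue on $\gr^\kappa_VA$ for $\kappa>n-\theta$. The two ranges cover the spectrum and have a spectral number in common. Hence $c=\pm1$, and it is the only eigenvalue of $\gamma$. \fin

\parag{Remark} Let $e\in\Oc$, and let $\chi$ be tangent to the identity. The operator $\phi\mapsto e\cdot\phi\circ\chi$ acts by $e(0)$ on each $\m^j/\m^{j+1}$. So it has a single eigenvalue on any Artinian quotient of $\Oc$ to which it descends. This is how the lemma will be applied. \hfill$\square$

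\section{Generic Torelli theorems.}

In this section ``general'' means ``in a dense Zariski open set''. For germs, it refers to their jets of a fixed sufficiently high order.

\subsection{The criterion.}

\begin{thm}\label{criterion}
Let $F$ be an algebraic family of singularities in $\m^3$, and let $\beta\leq(n-5)/2$. Suppose that, for general $t$, the Kodaira--Spencer image contains an ideal $T$ of $A_t$ such that
$$V^{>\beta}A_t\subset T\qquad\text{and}\qquad V^{(n-1)/2}A_t\subset T\cdot V^{>\beta+1}A_t .$$
Then $F_t$ is determined by its periods for general $t$.
\end{thm}

\parag{Proof} Put $\alpha:=n-\beta\geq(n+5)/2$. We may assume that the family is regular and that the hypothesis holds everywhere.

For large $M$, every $U_t^\alpha$ contains $\m^M$ and $b^M$. Modulo these, $U_t^\alpha$ is the kernel of the map sending $\phi$ to the classes of the $[z^\nu\phi]$, $|\nu|<M$, in $V^{>0}/V^\alpha$. This is a map of algebraic bundles by Lemma \ref{regular}. We shrink $S$ so that it has constant rank. Holomorphic sections of $V^\alpha A$ then lift locally to $U^\alpha$.

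Now let $f$ be a member of the family over the set $S^0$ of Corollary \ref{extend}, and let $\rho:H(f)\to H(f')$ be a period isomorphism. Put
$$\kk:=I^\alpha,\qquad\pp:=I^{>(n+1)/2}.$$
Lemma \ref{ideals} and Proposition \ref{product} give
\begin{equation}\label{incl}
\pp^2\subset J^2,\quad\pp\,\partial\kk\subset J^3,\quad(\partial\kk)^2\subset J^3,\quad\kk^2\subset J^5,\quad J\,\partial\kk\subset\kk .
\end{equation}
As $J\subset\m^2$, the first inclusion shows that $\kk\subset\pp\subset\m^2$.

\smallskip

{\em Step 1: reduction to $f'\in f+\kk$.} Extend $\rho$ by Corollary \ref{extend}, and apply Proposition \ref{coord}. We can write $F'-F=h+\xi F$, where $h$ is the constant term of a holomorphic section of $U^\alpha$. By Lemma \ref{ideals} we may apply Lemma \ref{diff} with $\delta=1$. So the $\xi_i$ annihilate $V^{(n-1)/2}A$, and (\ref{ann}) gives $\xi_i\in J+\pp$.

By (\ref{incl}), Lemma \ref{normal} applies. We may therefore assume that $f'=f+h$ for some $h\in\kk$, with $\rho$ still $\alpha$-normalized.

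\smallskip

{\em Step 2: the parallel transport.} By (\ref{incl}) we have $|\nabla h|=O(|\nabla f|^{3/2})$. So the family $f+th$ is $\mu$-constant for all $t\in\C$, and (\ref{taylor}) holds. We claim that
\begin{equation}\label{higher}
b^{-p}[h^p\phi]\in bE+V^{\alpha-1}E\qquad\text{for }p\geq2 .
\end{equation}
Put $L_j:=\kk J^j+(\partial\kk)J^{j+1}+J^{j+2}$. Then $L_{j+1}=JL_j$, $\partial L_{j+1}\subset L_j$ and $\partial L_0\subset\partial\kk+J$. By (\ref{rule}), $[L_{j+2}]\subset b[L_j]$ and $[L_1]\subset b[\partial\kk+J]$. Hence
$$[L_{2p-1}]\subset b^p[\partial\kk+J]\subset b^p\,(bE+V^{\alpha-1}E).$$
Since $h^2\in J^5$, we have $h^p\in J^{2p+1}$ for even $p\geq 2$ and $h^p\in hJ^{2p-1}$ for odd $p\geq3$. In both cases $h^p\in L_{2p-1}$, which proves (\ref{higher}).

For $p=1$, choose $h+bh_1+\cdots\in U^\alpha$. Then $b^{-1}[h\phi]\equiv-[h_1\phi]$ modulo $bE+V^{\alpha-1}$. Altogether
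$$\Pi_*[\phi]'\equiv[(1+h_1)\phi]\quad\text{modulo }bE+V^{\alpha-1}.$$

{\em Step 3: $\gamma:=\Pi\circ\rho$ is $\pm1$.} Put $\theta:=\alpha-1$. Step 2 shows that $\Pi_*E'\subset E+V^\theta$. As $\rho$ is $\alpha$-normalized, there are $e\in\Oc$ and $\chi$ tangent to the identity with
$$\gamma_*[\phi]\equiv[e\cdot\phi\circ\chi]\quad\text{modulo }bE+V^\theta .$$
So $\gamma_*$ preserves $E+V^\theta$, and it has a single eigenvalue on $A/V^\theta A$.

The ideal $T$ is proper by Lemma \ref{ideals}, and $V^{(n-1)/2}A\neq0$. So the hypothesis and Nakayama's lemma give $V^{>\beta+1}A\neq V^{(n-1)/2}A$. Since $\beta+1=n-\theta$, the spectrum meets $]n-\theta,\theta[$. Lemma \ref{sign} gives $\gamma=\pm1$.

\smallskip

{\em Step 4: conclusion.} We now have $\Pi_*E'=E$. By (\ref{taylor}) and (\ref{higher}) this forces $b^{-1}[h]\in E$, that is $h\in J$. The same two formulas, applied to $th$, show that the Brieskorn module of $f+th$ is transported into $E$. It is transported onto $E$ because the spectrum is constant. By Lemma \ref{trivial}, $\Pi$ is induced by a right equivalence, and $\rho=\pm\Pi^{-1}$. \fin

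\subsection{Arbitrary singularities in many variables.}

\begin{thm}\label{many}
Let $f\in\m^m$, $m\geq3$, be a singularity. Let $k$ be an integer such that $|z|^{k-1}=o(|\nabla f|)$ at $0$, and put $\lambda:=k/(m-1)$. Suppose that
\begin{equation}\label{bounds}
n\Big(\frac12-\frac1m\Big)\geq k(k+2)\qquad\text{or}\qquad n\Big(\frac12-\frac{1+\lambda}{m}\Big)\geq\lambda^2+3\lambda+\frac12 .
\end{equation}
This is the case whenever $n\geq400\,\lambda^4$. Then $f+h$ is determined by its periods for general $h\in\m^k$.
\end{thm}

\parag{Proof} We have $k>m$, so $\lambda>1$. For $h\in\m^k$ we have $|\nabla h|=o(|\nabla f|)$. So the jets of the $f+h$ form an algebraic family in $\m^m$, whose Kodaira--Spencer image is $T:=\m^kA$ at every point. By Lemma \ref{ideals}, $\m^{kp}A\subset V^{\alpha_1+p}A$ for all $p$. We check the hypotheses of Theorem \ref{criterion} with Lemma \ref{order}.

Under the first inequality, $\alpha_1+k(k+2)\leq n/2$. Take $\beta:=\alpha_1+k-1$. Then $\beta\leq(n-5)/2$ and $V^{>\beta}A\subset T$, and
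$$V^{(n-1)/2}A\subset\m^{k(k+2)}A=T\cdot\m^{k(k+1)}A\subset T\cdot V^{>\beta+1}A .$$

Under the second inequality, take $\beta:=n/m+\lambda$, so that $V^{>\beta}A\subset T$. The inequality reads $n/m+\lambda(\beta+3)\leq(n-1)/2$. In particular $\beta\leq(n-5)/2$. Put $p:=\lceil\beta+1\rceil$. As $p+1<\beta+3$, we get
$$V^{(n-1)/2}A\subset\m^{k(p+1)}A=T\cdot\m^{kp}A\subset T\cdot V^{>\beta+1}A .$$

Finally let $n\geq400\lambda^4$. If $m\geq4(1+\lambda)$, the second inequality holds. Otherwise $k+1<\lambda(4\lambda+3)+1<8\lambda^2$, so $6k(k+2)<384\lambda^4$ and the first one holds. \fin

\bigskip

The first inequality uses only part i) of Lemma \ref{order} and the classical bound $\alpha_1\leq n/m$.

\begin{cor}
Let $C$ be an irreducible component of the variety of high order jets with Milnor number $\mu$. Suppose that its general member satisfies the hypotheses of Theorem \ref{many} for some fixed $m$ and $k$. Then its general member is determined by its periods. So Hertling's period maps, marked and unmarked, are generically injective on the corresponding components of his moduli spaces.
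\end{cor}

\parag{Proof} A general $f\in C$ lies on no other component, so $C$ contains the irreducible family $f+\m^k$. The Kodaira--Spencer image of the smooth locus of $C$ therefore contains $\m^kA$, and the previous proof applies. \fin

\parag{Examples}
\begin{enumerate}[1)]
\item Let $g(x)\in\m^3$ be any singularity, and choose $k$ with $|x|^{k-1}=o(|\nabla g|)$. The same $k$ works for $g(x)+y_1^3+\dots+y_r^3$. So the theorem applies to this germ as soon as $r\geq6k(k+2)$.
\item Let $f=P+Q$ be superisolated: $P$ and $Q$ are forms of degrees $m\geq 3$ and $m+1$, and $Q$ does not vanish at the singular points of the projective hypersurface $P=0$. These isolated singular points may be of any type. Then $|\nabla f|\geq c|z|^m$, so we may take $k=m+2$. For $n\geq210$ the first inequality in (\ref{bounds}) holds if $m\leq5$, and the second if $m\geq6$. For large $m$, already $n\geq10$ is enough. \hfill$\square$
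\end{enumerate}

\subsection{Non-degenerate singularities.}

In the two situations of (F4) the ideals $\Nc^\alpha$ can replace the $I^\alpha$. A derivative then lowers the filtration only by one weight, and this lets us reach three variables. Put
$$\sigma:=\max_{w\in W}\sum_iw_i,\qquad\delta:=\max_{w\in W,\ i}w_i .$$
Put $\eta:=\sigma$ in the Newton non-degenerate case, and $\eta:=\delta$ in the semi-quasi-homogeneous case.

\begin{lemma}\label{split}
For $\kappa,\kappa'\geq\sigma$ we have $\Nc^{>\kappa+\kappa'+\eta-\sigma}\subset\Nc^{>\kappa}\cdot\Nc^{>\kappa'}$.
\end{lemma}

\parag{Proof} Let $z^\nu$ be a monomial of the left-hand side. We look for a divisor $z^{\nu'}\in\Nc^{>\kappa}$ with $z^{\nu-\nu'}\in\Nc^{>\kappa'}$. In the Newton case put $c:=\kappa/(\kappa+\kappa')$ and $\nu'_i+1:=\lceil c(\nu_i+1)\rceil$. Then $\nu_i-\nu'_i+1\geq(1-c)(\nu_i+1)$, which suffices. In the other case take a minimal divisor lying in $\Nc^{>\kappa}$. It satisfies $w(\nu')\leq\kappa-\sigma+\delta$, which suffices. \fin

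\begin{thm}\label{newton}
Fix a convenient Newton polyhedron, or a system of weights, of singularities in $\m^3$, and suppose that
$$n-2>2\sigma+4\delta+2\eta .$$
Then, for every non-degenerate principal part, the general germ with this principal part is determined by its periods. So is the general germ with the given polyhedron or weights.
\end{thm}

\parag{Proof} In both cases the jets form an algebraic family; for the constancy of $\mu$ see [K.~76]. Put $\beta:=1+\sigma$. Adding an element of $\Nc^{>\beta}$ does not change the principal part, so the Kodaira--Spencer image contains $T:=V^{>\beta}A$. With $\alpha:=n-\beta$, the hypothesis reads
$$\alpha>1+\sigma+4\delta+2\eta .$$
Let $f$ be a member of the family over $S^0$, and let $\rho:H(f)\to H(f')$ be a period isomorphism.

\smallskip

{\em Step 1: the ideals.} For $\kappa\geq\alpha$ put $\pp:=\Nc^{\kappa-1-\delta-\eta}$, and let $\kk$ be $\Nc^\kappa$ or $\Nc^{>\kappa}$. For each $w\in W$, the elements of $\pp$ have weight $>3\delta+\eta$, and those of $\partial J$ have weight $\geq1-2\delta$. Hence
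$$\pp\subset\m^2,\qquad\pp^2\,\partial J\subset\kk,\qquad\pp\,\partial\kk\subset\kk,\qquad\partial\kk\subset\Nc^{\kappa-\delta}\subset\m\,\Nc^{\kappa-2\delta}\subset\m\,\pp .$$
So Lemma \ref{normal} applies to these pairs.

\smallskip

{\em Step 2: reduction to $f'\in f+\Nc^\alpha$.} By Corollary \ref{extend} and Proposition \ref{coord} we can write $F'-F=h+\xi F$, with $h\in\Nc^\alpha$ for all $t$. By Lemmas \ref{diff} and \ref{split}, the $\xi_i$ annihilate $V^{>2\beta+\delta+\eta-\sigma}A$. So $\xi_i\in J+\Nc^{\alpha-1-\delta-\eta}$. By Step 1 with $\kappa=\alpha$, we may assume that $f'\in f+\Nc^\alpha$ and that $\rho$ is $\alpha$-normalized.

\smallskip

{\em Step 3: in such a situation $\Pi\circ\rho=\pm1$.} Put $h:=f'-f$ and $\theta:=\alpha-\delta$. Then $J+\Nc^\theta=J'+\Nc^\theta$. So $A/V^\theta$ and $A'/V^\theta$ are the same filtered quotient of $\Oc$. On it, $\rho_*$ induces an operator $\phi\mapsto e\cdot\phi\circ\chi$, which has a single eigenvalue.

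The function $h$ has weight $>1$ for every $w\in W$. So (\ref{taylor}) gives $\Pi_*[\phi]'\equiv[\phi]$ modulo $V^{>\kappa}$, for all $\kappa$ and all $\phi\in\Nc^\kappa$. Thus $\Pi_*$ maps $\gr_VE'$ to $\gr_VE$, and it induces the identity on $\gr_V(A/V^\theta)$.

Finally $\Nc^{n/2}\subset\m\,\Nc^{n/2-\delta}$. By Nakayama's lemma the spectrum meets the interval $[n/2-\delta,n/2[$, which is contained in $]n-\theta,\theta[$. Lemma \ref{sign} applies.

\smallskip

{\em Step 4: induction.} Suppose that $h\in\Nc^\kappa$ with $\kappa\geq\alpha$. By Step 3, $\Pi_*[1]'\in E$. In (\ref{taylor}) with $\phi=1$, the terms with $p\geq2$ lie in $V^{>\kappa-1}$. So $[h]\in bE+V^{>\kappa}$, and we can write $h=\zeta f+h'$ with a vector field $\zeta$ and $h'\in\Nc^{>\kappa}$.

As $\zeta f\in\Nc^\kappa$, rule (\ref{rule}) gives
$$b\,[\zeta(\psi)+\psi\dv\zeta]=[\psi\cdot\zeta f]\in V^\kappa\qquad\text{for all }\psi\in\Oc .$$
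Taking $\psi=1$ and then $\psi=z_i$, we find $\zeta_i\in J+\Nc^{\kappa-1}$. By Step 1, a coordinate change tangent to the identity carries $f'$ into $f+\Nc^{>\kappa}$, and $\rho$ remains $\alpha$-normalized.

After finitely many such steps, $h$ lies in $\m^\mu$, hence in the Jacobian ideal of every $f+th$. By Lemma \ref{trivial}, $\Pi$ is then induced by a right equivalence. By Step 3, $\rho=\pm\Pi^{-1}$. \fin

\parag{Examples}
\begin{enumerate}[1)]
\item In the Newton case $\delta<\sigma$, so $8\sigma\leq n-2$ is enough. A compact facet has, for each $i$, a vertex with $\nu_i\geq1$, so $w_i\leq1$ and $\sigma\leq n$. Hence, for every convenient polyhedron $\Gamma$ in $n\geq3$ variables, the theorem applies to $d\Gamma$ for all integers $d\geq8n/(n-2)$, in particular for $d\geq24$.
\item In the semi-quasi-homogeneous case $\delta<1/2$, so $n/2-\sum w_i\geq5/2$ is enough. This contains the range of [H.~02b].
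\item Let $P$ define any smooth projective hypersurface of degree $d\geq3$, with $(n-2)d>2n+6$. For instance, take a plane curve of degree $d\geq13$ or a surface of degree $d\geq8$. Then $P+h$ is determined by its periods for general $h\in\m^{d+1}$. \hfill$\square$
\end{enumerate}

\section{References.}

\begin{itemize}
\item{[B.~09]} Barlet, D. {\it Le th\`eme d'une p\'eriode \'evanescente}, arXiv:0912.0135 (2009).
\item{[Br.~70]} Brieskorn, E. {\it Die Monodromie der isolierten Singularit\"aten von Hyperfl\"achen}, Manuscripta Math. 2 (1970), p.~103--161.
\item{[B-P-S]} Brosnan, P., Pearlstein, G., Schnell, C. {\it The locus of Hodge classes in an admissible variation of mixed Hodge structure}, C. R. Math. Acad. Sci. Paris 348 (2010); arXiv:1002.4422.
\item{[C-D-K]} Cattani, E., Deligne, P., Kaplan, A. {\it On the locus of Hodge classes}, J. Amer. Math. Soc. 8 (1995), p.~483--506.
\item{[C-D-T]} Cox, D., Donagi, R., Tu, L. {\it Variational Torelli implies generic Torelli}, Invent. Math. 88 (1987), p.~439--446.
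\item{[De.~70]} Deligne, P. {\it \'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lect. Notes in Math. 163, Springer (1970).
\item{[Do.~83]} Donagi, R. {\it Generic Torelli for projective hypersurfaces}, Compositio Math. 50 (1983), p.~325--353.
\item{[G-H]} Gauss, F., Hertling, C. {\it $\mu$-constant monodromy groups and Torelli results for the quadrangle singularities and the bimodal series}, J. Singul. 18 (2018), p.~119--214.
\item{[H.~95]} Hertling, C. {\it Ein Torellisatz f\"ur die unimodalen und bimodularen Hyperfl\"achensingularit\"aten}, Math. Ann. 302 (1995), p.~359--394.
\item{[H.~02a]} Hertling, C. {\it Frobenius manifolds and moduli spaces for singularities}, Cambridge Tracts in Math. 151 (2002).
\item{[H.~02b]} Hertling, C. {\it Generic Torelli for semiquasihomogeneous singularities}, in Trends in Singularities, Birkh\"auser (2002).
\item{[H.~11]} Hertling, C. {\it $\mu$-constant monodromy groups and marked singularities}, Ann. Inst. Fourier 61 (2011), p.~2643--2680.
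\item{[J-K-S-Y]} Jung, S.-J., Kim, I.-K., Saito, M., Yoon, Y. {\it Hodge ideals and spectrum of isolated hypersurface singularities}, Ann. Inst. Fourier 72 (2022); arXiv:1904.02453.
\item{[K.~76]} Kouchnirenko, A. G. {\it Poly\`edres de Newton et nombres de Milnor}, Invent. Math. 32 (1976), p.~1--31.
\item{[M-Y]} Mather, J., Yau, S. S.-T. {\it Classification of isolated hypersurface singularities by their moduli algebras}, Invent. Math. 69 (1982), p.~243--251.
\item{[KS.~83]} Saito, K. {\it The higher residue pairings $K_F^{(k)}$ for a family of hypersurface singular points}, Proc. Sympos. Pure Math. 40, part 2 (1983), p.~441--463.
\item{[S.~88]} Saito, M. {\it Exponents and Newton polyhedra of isolated hypersurface singularities}, Math. Ann. 281 (1988), p.~411--417.
\item{[S.~90]} Saito, M. {\it Mixed Hodge modules}, Publ. RIMS 26 (1990), p.~221--333.
\item{[S.~91]} Saito, M. {\it Period mapping via Brieskorn modules}, Bull. Soc. Math. France 119 (1991), p.~141--171.
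\item{[S-S]} Scherk, J., Steenbrink, J. {\it On the mixed Hodge structure on the cohomology of the Milnor fibre}, Math. Ann. 271 (1985), p.~641--665.
\item{[S-Y]} Schnell, C., Yang, R. {\it Higher multiplier ideals}, arXiv:2309.16763.
\item{[V.~82]} Varchenko, A. N. {\it The complex exponent of a singularity does not change along strata $\mu=\mathrm{const}$}, Funct. Anal. Appl. 16 (1982), p.~1--9.
\item{[V-K]} Varchenko, A. N., Khovanskii, A. G. {\it Asymptotics of integrals over vanishing cycles and the Newton polyhedron}, Soviet Math. Dokl. 32 (1985), p.~122--127.
\end{itemize}

\end{document}
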